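\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calv}{{\mathcal V}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}

\title[Finite covers by hypersurface links]{Newton polyhedra, planar networks and finite covers of plumbed 3--manifolds by hypersurface links}
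\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rational homology sphere link of a complex normal surface singularity is finitely covered by the link of an isolated hypersurface singularity in $\C^3$. More generally, this holds for every link with planar resolution graph, with no condition on genera or self-intersections.

The proof attaches an electrical network to the link. Tutte's spring embedding turns the pieces of the network into Newton polyhedra, and an elimination theorem assembles them into a single equation. We also show that one polyhedron is not enough: some rational homology sphere links are not covered by the link of any Newton non-degenerate hypersurface.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} The links of complex normal surface singularities are the plumbed 3--manifolds of connected negative definite graphs. Among the best understood are the links of Newton non-degenerate hypersurfaces in $\C^3$. Their graphs can be read from the Newton polyhedron \cite{Oka}, and for rational homology spheres the link essentially determines the polyhedron \cite{BN}. L\'aszl\'o, Nagy and N\'emethi \cite{LNN} showed that a part of this picture survives for an arbitrary rational homology sphere link. They attach polytopes to its graph and express the Seiberg--Witten invariants by lattice points, in the same shape as the Khovanskii--Morales formula for the geometric genus.

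Their polytopes do not come with an equation. So one would like to know how far an arbitrary link is from the link of an actual hypersurface.

\subsection{} Which 3--manifolds are hypersurface links is a long-standing question, see e.g. \cite[Question 1]{CPS}. Many singularity links are not, for instance those whose canonical cycle is not integral. For this reason, equations are usually sought for a finite cover.

Neumann \cite{N83} proved that the universal abelian cover of a weighted homogeneous singularity with rational homology sphere link is a Brieskorn complete intersection. Neumann and Wahl \cite{NW03} conjectured that this cover is a complete intersection for all $\Q$--Gorenstein singularities with such links. This is true for splice quotients \cite{NW05}, which include the rational singularities \cite{Okuma}, but it is false in general \cite{LMN}. The splice construction needs arithmetic conditions on the graph, and it produces complete intersections of arbitrarily large codimension. For hypersurfaces, the closest earlier result is that every cusp is covered by a hypersurface cusp \cite[Proposition 4.1]{NW03}. This leads to the following question.

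\vspace{2mm}

{\bf Problem:} {\em Is a given singularity link finitely covered by the link of an isolated hypersurface singularity in $\C^3$?}

\vspace{2mm}

\subsection{} We answer it for all rational homology sphere links, and for many others. Links are oriented, coverings are unbranched and preserve orientation, and the smooth germ counts as a hypersurface.

\begin{theorem}\label{th:main}
Let $M$ be the link of a normal surface singularity with planar resolution graph. Then $M$ is finitely covered by the link of an isolated hypersurface singularity in $\C^3$. In particular, this holds whenever $M$ is a rational homology sphere.
\end{theorem}

A covering of the graph induces a covering of the link. Hence the conclusion also holds if the graph embeds in the real projective plane. Since the complete graph on six vertices does so, this includes all links with at most six nodes, i.e. vertices of positive genus or of valency at least three.

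By Theorem \ref{th:main}, no property of hypersurface links which is invariant under commensurability can exclude a rational homology sphere link. For Newton non-degenerate germs the situation is different.

\begin{theorem}\label{th:nnd}
There is a rational homology sphere singularity link which is not finitely covered by the link of any Newton non-degenerate isolated hypersurface singularity in $\C^3$.
\end{theorem}

Theorem \ref{th:main} is a statement about links: we do not claim that a given analytic germ is a quotient of a hypersurface. We also do not settle the Problem for arbitrary non-planar graphs. Planarity is not necessary, since the superisolated singularity whose tangent cone consists of $n$ general lines has the complete graph on $n$ vertices.

\subsection{} The proof has three parts. First, we encode the rational intersection form of the link in an electrical network, and we show that the network, together with the Euler characteristics of the Seifert pieces, controls the existence of coverings. This is a form of Neumann's decomposition matrix, and the argument uses his methods \cite{N97,N01}.

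Second, let $\{f=0\}$ be a hypersurface and let $F(u)$ be a monic polynomial whose coefficients are functions of very high order. The complete intersection $\{f=F(u)=0\}$ deforms to $\{f-\tau u=F(u)=0\}$, which is a hypersurface for $\tau\neq0$. We prove that, for suitably general $F$, the link does not change. The model for this is Teissier's deformation of a monomial curve to a plane branch \cite{Te}. It allows us to take branched covers repeatedly without leaving $\C^3$.

Third, a branched cover can replace an edge of the network by a whole planar network. The Newton polyhedron of the required polynomial $F$ comes from Tutte's spring embedding and the Maxwell--Cremona lifting, as in the classical proof of Steinitz's theorem \cite{Tu,RG}.

\subsection{} Section \ref{s:prel} introduces toroidal models and their networks, and puts the link into a normal form. The covering criterion is proved in section \ref{s:cov}, and the elimination theorem in section \ref{s:elim}. In section \ref{s:newton} we realize all planar networks by hypersurfaces. Section \ref{s:proofs} contains the proofs of the two theorems.

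\section{Preliminaries}\label{s:prel}

General references for resolutions, links and rational intersection numbers are \cite{Mu,N81}.

\subsection{Toroidal models.}\label{ss:models}
Let $(X,o)$ be a normal surface singularity. A {\em toroidal model} is a proper map $\pi:Z\to X$ from a normal surface, an isomorphism over $X\setminus o$, with the following property. The reduced fiber $E=\pi^{-1}(o)=\bigcup_{v\in\calv}E_v$ is a curve, and at each point of $E$ the pair $(Z,E)$ is isomorphic to
$$(\C^2,\{z_1z_2=0\})/G\qquad\mbox{or}\qquad(\C^2,\{z_1=0\})/G,$$
where $G$ is a finite cyclic diagonal group acting freely outside the origin. Points of the first kind are called {\em edges}. Points of the second kind with $G\neq1$ are called {\em legs}, of order $|G|$. The set $\calv$ and the edges form a connected graph, possibly with loops and multiple edges.

Toroidal models are obtained from good resolutions by contracting chains of rational curves. The graphs of two good resolutions of a germ differ by blow-ups and blow-downs. Therefore two germs with a common resolution graph have toroidal models with the same numerical data.

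The two branches of $E$ at an edge $\epsilon$ have intersection number $c_\epsilon=1/|G|$. We call these branches {\em half-edges}. If $\eta$ is one of them, then $\bar\eta$ denotes the other, and $c_\eta:=c_\epsilon$. Let $\delta_v$ be the number of half-edges at $v$ and let $g_v$ be the geometric genus of $E_v$. We put
\begin{equation}\label{eq:ekappa}
\begin{split}
e_v&:=-E_v^2+2\sum_{\epsilon\ {\rm loop\ at}\ v}c_\epsilon,\\
\kappa_v&:=(K_Z+E)\cdot E_v=2g_v-2+\delta_v+\sum_{{\rm legs\ on}\ E_v}\Big(1-\frac1{|G|}\Big).
\end{split}
\end{equation}

\subsection{The Seifert pieces of the link.}\label{ss:seifert}
The link $M$ is glued from Seifert manifolds $M_v$ along tori $T_\epsilon$. The regular fiber of $M_v$ is the meridian of $E_v$, and the singular fibers correspond to the legs. The base $\Sigma_v$ has genus $g_v$, has $\delta_v$ boundary circles, and has orbifold Euler characteristic $-\kappa_v$.

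For a half-edge $\eta$ of $\epsilon$, let $\phi_\eta\in H_1(T_\epsilon,\Z)$ be the meridian of that branch. Then $\phi_\eta$ and $\phi_{\bar\eta}$ span a sublattice of index $1/c_\epsilon$. If $\eta$ is at $v$, the orientation of the basis $(\phi_\eta,\phi_{\bar\eta})$ relative to $\partial M_v$ is the same for all $\eta$ and all models. For $\delta_v>0$, the kernel of $H_1(\partial M_v,\Q)\to H_1(M_v,\Q)$ is spanned by
\begin{equation}\label{eq:kernel}
\phi_\eta-\phi_{\eta_0}\quad(\eta\mbox{ at }v)\qquad\mbox{and}\qquad
\sum_{\eta\ {\rm at}\ v}c_\eta\,\phi_{\bar\eta}-e_v\,\phi_{\eta_0},
\end{equation}
where $\eta_0$ is a fixed half-edge at $v$. The last class is Mumford's relation between meridians.

\subsection{Networks.}
A {\em network} is a finite connected graph, with loops and multiple edges allowed, together with a root vertex $r$ and a {\em conductance} $\gamma_\epsilon\in\Q_{>0}$ for each edge. We write $\gamma_\eta=\gamma_\epsilon$ for both half-edges of $\epsilon$.

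Let $Z$ be a toroidal model with a chosen root $r\in\calv$. A {\em root cycle} is a rational cycle $m=\sum_vm_vE_v$ with $m\cdot E_r<0$ and $m\cdot E_v=0$ for $v\ne r$. It is a positive multiple of the dual cycle $E_r^*$, and all $m_v$ are positive. Put $\rho:=-m^2$. For an edge $\epsilon$ with ends $v_1,v_2$ define
\begin{equation}\label{eq:gamma}
\gamma_\epsilon:=m_{v_1}m_{v_2}c_\epsilon/\rho .
\end{equation}
These numbers do not depend on the scaling of $m$, and they define the network $\caln(Z)$. Expanding $m_v(m\cdot E_v)$ gives
\begin{equation}\label{eq:ev}
\frac{m_v^2e_v}{\rho}=\sum_{\eta\ {\rm at}\ v}\gamma_\eta+
\begin{cases}1&\mbox{if }v=r,\\0&\mbox{otherwise.}\end{cases}
\end{equation}

\begin{definition}\label{def:over}
A network $\caln'$ {\em lies over} $\caln$ if there are a map of graphs $p:\caln'\to\caln$, defined on vertices and half-edges, and numbers $\theta_{v'}\in\Q_{>0}$ such that $p^{-1}(r)=\{r'\}$, $\theta_{r'}=1$, and
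\begin{equation}\label{eq:over}
\sum_{\eta'\ {\rm at}\ v',\ p(\eta')=\eta}\gamma_{\eta'}=\theta_{v'}\gamma_\eta
\end{equation}
for every vertex $v'$ of $\caln'$ and every half-edge $\eta$ at $p(v')$.

We call $\caln$ {\em realizable} if $\caln(Z')$ lies over $\caln$ for some rooted toroidal model $Z'$ of an isolated hypersurface singularity in $\C^3$.
\end{definition}

\subsection{A normal form.}

\begin{lemma}\label{lem:normal}
It is enough to prove Theorem \ref{th:main} for singularities having a toroidal model with planar graph, without legs, and with $g_v\geq1$ and $\kappa_v>0$ for all $v$.
\end{lemma}

\begin{proof}
If $\pi_1(M)$ is finite, then $M$ is covered by $S^3$. A cusp, and hence a quotient-cusp, is covered by a hypersurface cusp \cite[Proposition 4.1(2)]{NW03}. In all other cases the minimal good resolution has a node. Contract all curves other than the nodes, and let $Z$ be the resulting toroidal model.

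Assume first that $Z$ has no edges. Then $M$ is a Seifert manifold with infinite fundamental group, so it is covered by a circle bundle of negative Euler number over a surface of genus $g\geq1$. For $g\geq2$ this bundle has the required form. For $g=1$ it is covered fiberwise by the bundle of Euler number $-1$, the link of $x^2+y^3+z^6=0$.

Now assume that $Z$ has edges. By (\ref{eq:ekappa}) each vertex has $\kappa_v>0$, unless it is a {\em fork}: a rational curve with one half-edge and two legs of order $2$. Two forks are not adjacent, because quotient-cusps have been excluded.

We use \cite[Lemma 5.1]{N97}, in the form recalled in the proof of \cite[Lemma 3.1]{N01}. If $\kappa_v>0$, then for all sufficiently divisible $d$ and $n$ there is a connected cover of $M_v$ of degree $dn^2$ without singular fibers, in which each boundary torus $T$ has $d$ preimages, each corresponding to the subgroup $nH_1(T,\Z)$. For $n$ large its base has positive genus. Choose the same $n$ and the same even $d$ for all such $v$. The piece of a fork is the twisted interval bundle over the Klein bottle. It is covered by $d/2$ copies of $T^2\times[0,1]$ with the same behavior on the boundary. These covers glue to a connected cover of $M$.

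This cover is the link of a normal germ, finite over $X$, and the normalization of $Z$ in it is a toroidal model without legs. Contract the curves over the forks, which are rational with two half-edges. The resulting graph arises from that of $Z$ by replacing edges by parallel edges and forks by loops. So it is planar.
\end{proof}

\section{A covering criterion}\label{s:cov}

\subsection{} We use the following fact \cite[Lemma 3.2]{N01}. Let $\Sigma$ be a compact connected orientable surface of positive genus, and prescribe a partition of $b$ for each boundary circle. A connected $b$--fold cover of $\Sigma$ with these boundary degrees exists if and only if the total number of parts is congruent to $b\chi(\Sigma)$ modulo $2$.

\subsection{}\label{ss:criterion} Let $Z$ and $Z'$ be rooted toroidal models without legs, with links $M$ and $M'$, such that $\caln(Z')$ lies over $\caln(Z)$. Choose root cycles $m$ and $m'$. For a vertex $v'$ of $Z'$ put
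\begin{equation}\label{eq:ab}
a_{v'}:=\frac{m'_{v'}}{m_{p(v')}},\qquad b_{v'}:=\frac{\rho'}{\rho}\cdot\frac{\theta_{v'}}{a_{v'}} .
\end{equation}
For an edge $\epsilon'$ over $\epsilon$ define $\Phi_{\epsilon'}:H_1(T_{\epsilon'},\Q)\to H_1(T_\epsilon,\Q)$ by $\phi_{\eta'}\mapsto a_{v'}\phi_{p(\eta')}$, where $\eta'$ runs over the two half-edges of $\epsilon'$ and $v'$ is the vertex of $\eta'$.

\begin{proposition}\label{prop:cover}
Assume that $g_v\geq1$ for all vertices of $Z$, and that

(i) all $a_{v'}$ and $b_{v'}$ are integers, and each $\Phi_{\epsilon'}$ maps $H_1(T_{\epsilon'},\Z)$ into $H_1(T_\epsilon,\Z)$;

(ii) $\kappa_{v'}=b_{v'}\kappa_{p(v')}$ for all $v'$.

\noindent Then $M'$ is a finite cover of $M$.
\end{proposition}

\begin{proof}
Fix $v'$ and write $v=p(v')$, $a=a_{v'}$, $b=b_{v'}$. By (\ref{eq:ev}) and Definition \ref{def:over} we have $(m'_{v'})^2e_{v'}/\rho'=\theta_{v'}m_v^2e_v/\rho$, that is,
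\begin{equation}\label{eq:euler}
a\,e_{v'}=b\,e_v .
\end{equation}
If $Z$ has no edges, then neither has $Z'$, and both links are circle bundles. By (ii) and (\ref{eq:euler}), the fiberwise quotient of $M'$ by $\Z/a$ is the pullback of $M$ under a $b$--fold cover of $\Sigma_v$. So we may assume that there are edges.

Let $\eta'$ be a half-edge at $v'$ over $\eta$, let $\epsilon'$ be its edge, and let $v''$ be the vertex of $\bar\eta'$. The image of the integral lattice under $\Phi_{\epsilon'}$ has index
$$n_{\eta'}=a\,a_{v''}\frac{c_{\eta'}}{c_\eta}=\frac{\rho'}{\rho}\cdot\frac{\gamma_{\eta'}}{\gamma_\eta}.$$
Hence (\ref{eq:over}) gives, for each $\eta$ at $v$,
\begin{equation}\label{eq:index}
\sum_{\eta'\ {\rm at}\ v',\ p(\eta')=\eta}n_{\eta'}=ab .
\end{equation}

Modulo the fibers $\phi_{\eta'}$ and $\phi_\eta$, the map $\Phi_{\epsilon'}$ is multiplication by the positive integer $n_{\eta'}/a$. By (\ref{eq:index}) these integers form a partition of $b$ for each boundary circle of $\Sigma_v$. The number of parts is $\delta_{v'}\equiv\chi(\Sigma_{v'})=b\chi(\Sigma_v)\pmod 2$, by (ii). So a connected cover of $\Sigma_v$ with these boundary degrees exists. It has the same Euler characteristic and number of boundary circles as $\Sigma_{v'}$. We obtain an orientation preserving covering $q:\Sigma_{v'}\to\Sigma_v$ which maps the circle of $\eta'$ to the circle of $p(\eta')$ with degree $n_{\eta'}/a$.

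Write $M_v=\Sigma_v\times\R/\Z$ and $M'_{v'}=\Sigma_{v'}\times\R/\Z$. Let $\alpha\in H^1(M_v,\Z)$ be the class of the second projection. The maps $\Phi_{\epsilon'}$ pull it back to a class $\alpha'\in H^1(\partial M'_{v'},\Z)$. We claim that $\alpha'$ vanishes on the classes (\ref{eq:kernel}) of $M'_{v'}$. For the differences of fibers this is clear. By (\ref{eq:euler}) and (\ref{eq:index}), the image of the last class in $H_1(M_v,\Q)$ is
$$b\Big(\sum_{\eta\ {\rm at}\ v}c_\eta\phi_{\bar\eta}-e_v\phi_{\eta_0}\Big)=0 .$$
Since $H^2(M'_{v'},\partial M'_{v'};\Z)\simeq H_1(M'_{v'},\Z)$ has no torsion, $\alpha'$ extends to an integral class on $M'_{v'}$. The extension is represented by a map $(x,s)\mapsto as+g(x)$ with $g:\Sigma_{v'}\to\R/\Z$. Then
$$(x,s)\mapsto(q(x),\,as+g(x))$$
is a covering $M'_{v'}\to M_v$ which induces the maps $\Phi_{\epsilon'}$ on the boundary.

Two coverings $T_{\epsilon'}\to T_\epsilon$ which agree on homology differ by a homeomorphism of $T_{\epsilon'}$ isotopic to the identity. So the coverings of the pieces glue to a covering $M'\to M$.
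\end{proof}

\begin{remark}\label{rem:scale}
Replacing $m'$ by $\lambda m'$ multiplies all $a_{v'}$, $b_{v'}$ and $\Phi_{\epsilon'}$ by $\lambda$. Thus (i) holds for all sufficiently divisible $\lambda$.
\end{remark}

\section{Branched covers of hypersurfaces}\label{s:elim}

\subsection{The elimination theorem.}
Let $X=\{f=0\}\subset(\C^3,0)$ have an isolated singularity, and let $\pi:Z\to X$ be a toroidal model. A {\em polarization} is an effective Cartier divisor $A$ supported on $E$ such that $-A$ is $\pi$--ample and the ideal $I_X=\pi_*\calO_Z(-A)$ satisfies $I_X^k=\pi_*\calO_Z(-kA)$ for all $k\geq1$. Then $Z$ is the blow-up of $I_X$. Every rational cycle which has negative intersection with all $E_v$ has a multiple which is a polarization.

Fix a polarization $A$, an integer $h\geq2$, and coherent ideals $\fa_1,\dots,\fa_h\subset\calO_Z$ such that $\fa_h=\calO_Z$ outside $E$. For large $N$ the sheaf $\fa_i\cdot\calO_Z(-iNA)$ is generated near $E$ by a finite dimensional space $V_i\subset I_X^{iN}$. For $a_i\in V_i$ put
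\begin{equation}\label{eq:F}
F=u^h+a_1u^{h-1}+\dots+a_h,\qquad X_F=\{F=0\}\subset X\times\C .
\end{equation}

\begin{theorem}\label{th:elim}
For all sufficiently large $N$ and general $a_i\in V_i$, the germ $X_F$ is a normal surface singularity. It has the same resolution graph as an isolated hypersurface singularity in $\C^3$.
\end{theorem}

\begin{proof}
Let $I\subset\calO_{\C^3,0}$ be the preimage of $I_X$, and lift each $V_i$ linearly to $I^{iN}$. We will resolve the family
$$X_\tau=\{f-\tau u=F=0\}\subset(\C^4,0)$$
simultaneously near $\tau=0$. This is enough. Indeed, $X_0=X_F$, the germ $X_\tau$ is the hypersurface $\{F(f/\tau)=0\}$ for $\tau\ne0$, and isolated complete intersection surface singularities are normal.

Let $W\to\C^3$ be a log resolution of $f$ and $I$ which is an isomorphism outside the origin. Let $D$ be its reduced exceptional divisor and $\widetilde Z$ the strict transform of $X$. Write $I\calO_W=\calO_W(-B)$, so that $B$ has support $D$. The map $\widetilde Z\to X$ factors through $Z$, and $B|_{\widetilde Z}$ is the pullback of $A$.

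Near a point of $D$ let $t$ be an equation of $B$, and write $f=sg$, where $g$ is an equation of $\widetilde Z$ and the divisor of $s$ is supported on $D$. By compactness there is an integer $c\geq1$, independent of $N$, such that $s$ divides $t^c$ and $t^c|_{\widetilde Z}\in\fa_h\calO_{\widetilde Z}$ everywhere. Take $N\geq2c+1$.

Let $\mathcal L$ be the total space of $\calO_W(-NB)$. It has a local fiber coordinate $w$, and it maps to $\C^4$ by $u=t^Nw$. Define $\mathcal T\subset\mathcal L\times\C_\tau$ by
\begin{equation}\label{eq:T}
g=\tau\,(t^N/s)\,w ,
\end{equation}
and let $\mathcal D\subset\mathcal T$ be the preimage of $D$. Outside $\mathcal D$ this is the equation $f=\tau u$. On $\mathcal T$ we have $g\in(t^{c+1})$, so $\mathcal D$ lies over $D\cap\widetilde Z$. At a point of $D\cap\widetilde Z$ we may choose coordinates $(z_1,z_2,g)$ on $W$, and choose $t$ and $s$ to be monomials in $z_1,z_2$. Then $(z_1,z_2,w,\tau)$ are coordinates on $\mathcal T$.

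For $a\in V_i$ the function $\beta=a/t^{iN}$ is holomorphic on $W$. The functions $w^h$ and $\beta w^{h-i}$ span a linear system on $\mathcal T$ whose general member is $F/t^{hN}$. Let $\fb$ be its base ideal. In the above coordinates, let $\fb_0$ be the ideal generated by $w^h$ and the functions $\beta(z_1,z_2,0)w^{h-i}$. It contains $t^c$. Moreover, on $\mathcal T$,
$$\beta(z_1,z_2,g)-\beta(z_1,z_2,0)\in(g)\subset(t^{c+1})\subset t\,\fb_0 .$$
By Nakayama's lemma $\fb=\fb_0$ at the points of $\mathcal D$. The generators of $\fb_0$ do not involve $\tau$. Hence, in a neighborhood of $\mathcal D$, the zero set of $\fb$ lies in $\mathcal D$ and the triple $(\mathcal T,\mathcal D,\fb)$ is locally a product with the $\tau$--line.

The polynomial $F/t^{hN}$ is monic in $w$, so its zero set in $\mathcal T$ is proper over $\C^3\times\C_\tau$. Over a small neighborhood of $(0,0)$ it therefore lies in a relatively compact open set on which the local product description holds. On this set we principalize $\fb$, with boundary $\mathcal D$, by a procedure which commutes with smooth morphisms; see \cite[Theorem 3.35]{Ko}, and \cite{BM,Wl} for the analytic setting. We get a manifold $\mathcal Q$ on which $\fb$ is invertible and the preimage $\mathcal E$ of $\mathcal D$ has simple normal crossings. By functoriality $(\mathcal Q,\mathcal E)$ is again locally a product with the $\tau$--line.

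The moving part of our linear system on $\mathcal Q$ has no base points. Let $\mathcal S$ be a general member. By Bertini's theorem its fiber $\mathcal S_0$ is transversal to all strata of $\mathcal E_0$. By properness the same holds for $\mathcal S_\tau$ and $\mathcal E_\tau$ when $\tau$ is small. Thus $\mathcal S_\tau\to X_\tau$ is a good resolution of the germ at the origin, and an isomorphism outside the origin. The strata of its exceptional curve form smooth proper families over a disc. So their genera, incidences and self-intersections do not depend on $\tau$.
\end{proof}

By \ref{ss:models}, any toroidal model of $X_F$ has the same numerical data as a toroidal model of a hypersurface. We will use the theorem in this form, for two kinds of ideals $\fa_i$.

\subsection{Covers prescribed at finitely many points.}\label{ss:points}
Suppose that all $\fa_i$ equal $\calO_Z$ outside a finite set $S\subset E$. In the total space of $\calO_Z(-NA)$ consider the surface
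$$Z_F=\{w^h+\beta_1w^{h-1}+\dots+\beta_h=0\},\qquad\beta_i=a_i/t^{iN},$$
where $t$ is now a local equation of $A$. It is finite of degree $h$ over $Z$, and it is a modification of $X_F$. Let $N$ be large and the $a_i$ general.

The polynomial has distinct roots over the edges and legs outside $S$, so $Z_F\to Z$ is a local isomorphism there. Over the other points of $E\setminus S$, the surface $Z_F$ is smooth and transversal to the preimage of $E$, by Bertini's theorem. The preimage of each $E_v$ in $Z_F$ is irreducible. Indeed, the linear system contains the sections $\beta_h$ and $\beta_{h-1}w$, so it maps the ruled surface over $E_v\setminus S$ onto a two-dimensional image, and Bertini's irreducibility theorem applies.

Assume that $Z_F$, after a modification over $S$, becomes a toroidal model $Z'$. We take the curve over $E_r$ as its root. By the projection formula the pullback $m'$ of $m$ is a root cycle with
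\begin{equation}\label{eq:rho}
\rho'=h\rho,
\end{equation}
and its coefficient on the curve over $E_v$ is $m_v$. Each edge $\epsilon\notin S$ is replaced by $h$ parallel edges of conductance $\gamma_\epsilon/h$. So the contribution of these edges to (\ref{eq:over}) does not change.

\subsection{Cyclic covers.}
Since $X$ is Gorenstein, we may take for $K_Z$ the divisor of a generator of $\omega_X$. It is an integral Weil divisor supported on $E$. Given $A$, fix $k$ such that $L=K_Z+E+kA$ is effective.

\begin{lemma}\label{lem:cyclic}
Let $n\geq2$ be divisible by the orders of all legs of $Z$. For every sufficiently large $N$ there is a toroidal model $Z'$ of an isolated hypersurface singularity with the following properties.

(a) $Z'$ has no legs and has the same vertices as $Z$. Each edge of $Z$ is replaced by $n$ isomorphic copies. A root cycle of $Z$ gives a root cycle of $Z'$ with the same coefficients and with $\rho'=n\rho$.

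(b) If $Z$ has no legs and $n=2$, then $\kappa'_v=-2(N+k)\,A\cdot E_v$ for all $v$.
\end{lemma}

\begin{proof}
At an edge, $K_Z+E$ is Cartier, since $dz_1\wedge dz_2/z_1z_2$ is invariant. At a leg, $G$ acts on $dz_1\wedge dz_2/z_1$ by a faithful character, so the coefficient $l$ of $E$ in $L$ is prime to $|G|$. In particular $nL$ is Cartier.

Apply Theorem \ref{th:elim} with $h=n$, $\fa_n=\calO_Z(-nL)$ and $\fa_i=0$ for $i<n$. Then $F=u^n+a_n$, and the divisor of $a_n$ on $Z$ is $n(L+NA)+R$. Here $R$ is a smooth curve which avoids the edges and legs, is transversal to $E$, and meets every $E_v$.

Let $Z'$ be the normalization of $Z$ in $X_F$. Along $R$ it is smooth and totally ramified, so each $E_v$ has irreducible preimage. At the other points where $L$ is Cartier, it consists of $n$ disjoint copies of $Z$. At a leg, its pullback to $\C^2$ consists of $n$ sheets $u=z_1^l\cdot{\rm unit}$, which $G$ permutes freely. So $Z'$ consists there of $n/|G|$ copies of $\C^2$. This proves (a). In case (b), the Riemann--Hurwitz formula gives
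$$\kappa'_v=2\kappa_v+R\cdot E_v=2\kappa_v-2(L+NA)\cdot E_v=-2(N+k)\,A\cdot E_v .\qedhere$$
\end{proof}

\section{Planar networks and Newton polyhedra}\label{s:newton}

\subsection{Moves.}\label{ss:moves}
Let $\calh$ be a connected graph with conductances and with two distinct vertices $x,y$, called terminals. Its other vertices are called interior. Let $\xi$ be the function on the vertices with $\xi_x=0$, $\xi_y=1$ and $\sum_j\gamma_{ij}(\xi_j-\xi_i)=0$ at each interior vertex $i$. The {\em effective conductance} of $\calh$ is the total current $\gamma(\calh)=\sum_j\gamma_{xj}\xi_j$. In both sums there is one term for each edge.

We consider the following moves on a network.

\vspace{1mm}

(1) Attach a new vertex by a single edge of any conductance.

(2) Attach a loop of any conductance.

(3) Replace an edge $\epsilon$ with distinct ends $x,y$ by a graph $\calh$ with $\gamma(\calh)=\gamma_\epsilon$, where $\calh$ is

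\hspace{5mm}(a) a pair of parallel edges, or

\hspace{5mm}(b) a path of two edges, or

\hspace{5mm}(c) a simple 3--connected planar graph $\calh^+$ with its edge $xy$ deleted.

\begin{lemma}\label{lem:moves}
Every planar network is obtained from a single vertex, its root, by these moves.
\end{lemma}

\begin{proof}
We show that a planar network $\caln$ with at least one edge arises by a move from a planar network with fewer edges. This is clear if $\caln$ has a loop or parallel edges, so let $\caln$ be simple. Choose a block $\calb$ and a vertex $v\in\calb$ such that $\calb\setminus v$ contains neither the root nor a cut vertex of $\caln$. If $\calb$ is a single edge, we undo move (1). Otherwise $\calb$ is 2--connected.

Consider triples $(x,y,U)$ such that $U$ is a component of $\calb\setminus\{x,y\}$, $v\notin U$, and the distinct vertices $x,y$ are joined by a path in $\calb\setminus U$. Such triples exist: take $x=v$ and let $y$ be a neighbor of $v$. Choose one with $|U|$ minimal, and let $\calh$ consist of all edges meeting $U$. By 2--connectedness both $x$ and $y$ have neighbors in $U$. The graph $\calh^+=\calh\cup xy$ is a minor of $\calb$, so it is planar.

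If $|U|=1$, then $\calh$ is of type (b). If $|U|\geq2$, we claim that $\calh^+$ is 3--connected. Suppose that $\{x',y'\}$ separates it. Since $x$ and $y$ are adjacent in $\calh^+$, some component $U'$ of the complement lies in $U$. It is also a component of $\calb\setminus\{x',y'\}$, and not the only one. Any other component joins $x'$ to $y'$. So $U'=U$ by minimality, and then $\{x',y'\}=\{x,y\}$. But this pair does not separate $\calh^+$.

Finally, replace $\calh$ by one edge of conductance $\gamma(\calh)$. The resulting graph is a minor of $\caln$, has fewer edges, and still contains the root.
\end{proof}

\subsection{The polyhedron of a 3--connected graph.}\label{ss:poly}
Let $\calh$ be of type (c). Let $q$ be an edge with distinct ends of a rooted toroidal model $Z$, and label its ends $x$ and $y$. Near $q$, the surface $Z$ is the toric surface of a cone $\sigma=\langle n_x,n_y\rangle$ in a lattice $\Lambda$. The primitive vectors $n_x,n_y$ span a sublattice of index $1/c_q$. The root cycle is given near $q$ by the linear form $\ell$ with $\ell(n_x)=m_x$ and $\ell(n_y)=m_y$.

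The germ $(Z,q)\times(\C_w,0)$ corresponds to the cone $\hat\sigma=\langle n_x,n_y,n_w\rangle$ in $\Lambda\oplus\Z n_w$. Put $\ell(n_w)=0$. The slice $\Pi=\hat\sigma\cap\{\ell=1\}$ is a half-strip, with points
$$[\xi,\zeta]:=(1-\xi)\frac{n_x}{m_x}+\xi\frac{n_y}{m_y}+\zeta n_w,\qquad 0\le\xi\le1,\ \ \zeta\geq0 .$$

We draw $\calh$ in $\Pi$ using Tutte's theorem \cite{Tu}, in the weighted form of \cite[\S12.2]{RG}. It concerns a simple 3--connected planar graph with positive edge weights and a triangular face. Place that face at three non-collinear points, and place every other vertex at the weighted barycenter of its neighbors. Then the other vertices lie inside the triangle, and the straight edges form an embedding of the graph.

Choose a face of $\calh^+$ containing the edge $xy$, and a third vertex $j_0$ on it. Add the edges $xj_0$ and $yj_0$ inside this face if they are missing. Facial cycles of a 3--connected planar graph have no chords, so $xyj_0$ is now a face. By the maximum principle $0<\xi_{j_0}<1$. Apply Tutte's theorem with the conductances as weights and with
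$$P_x=[0,0],\qquad P_y=[1,0],\qquad P_{j_0}=[\xi_{j_0},1].$$
Then erase the edges which do not belong to $\calh$. By uniqueness of harmonic extensions, the first coordinate of the position $P_i$ of the vertex $i$ is $\xi_i$. Hence
\begin{equation}\label{eq:equil}
\sum_j\gamma_{ij}(P_j-P_i)=
\begin{cases}0&\mbox{for interior }i\ne j_0,\\-\gamma_\infty n_w&\mbox{for }i=j_0,\end{cases}
\end{equation}
with $\gamma_\infty>0$. Add the vertical ray $P_{j_0}+\R_{\geq0}n_w$, and call the resulting drawing $\Theta$. It meets $\partial\Pi$ only in $P_x$ and $P_y$.

\begin{lemma}\label{lem:poly}
Let $h$ be sufficiently divisible, and put $\lambda=h\,m_xm_yc_q/\gamma(\calh)$. There is a lattice polyhedron $\Delta=\Delta+\hat\sigma^\vee\subset\hat\sigma^\vee$ with the following properties.

(a) Its normal fan is the subdivision of $\hat\sigma$ defined by $\Theta$.

(b) The edge of $\Delta$ dual to $P_iP_j$ is a translate of the vector $\pm\lambda\gamma_{ij}\det(P_i,P_j,\,\cdot\,)$.

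(c) $\Delta$ has a vertex on each of the three rays of $\hat\sigma^\vee$, and one of these is the exponent of $w^h$.
\end{lemma}

\begin{proof}
The determinant is normalized by the lattice. To an oriented edge $ij$ attach the linear form $\omega_{ij}=\lambda\gamma_{ij}\det(P_i,P_j,\cdot)$. To the ray attach $\lambda\gamma_\infty\det(P_{j_0},n_w,\cdot)$. Orient $\Pi$ so that each form is positive on the left of its edge. By (\ref{eq:equil}), the forms of the edges leaving an interior vertex add up to zero. The interior of $\Pi$ is simply connected. So we can attach linear forms $\mu_R$ to the regions $R$ of $\Pi\setminus\Theta$ such that $\mu_{\rm right}-\mu_{\rm left}$ is the form of the edge between them. We normalize them by $\mu_R=h\zeta$ for the region along the bottom side. All $\mu_R$ are rational and proportional to $h$, so they are integral when $h$ is divisible enough.

The $\mu_R$ define a continuous piecewise linear function $\psi$ on $\hat\sigma$ with a strictly concave bend along each edge. Therefore $\psi=\min_R\mu_R$. Put $\Delta={\rm conv}\{\mu_R\}+\hat\sigma^\vee$. Every interior vertex of $\calh$ has valency at least three, so (a) and (b) hold.

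When a general vertical line crosses the edge $ij$ upwards, the slope of $\psi$ drops by
$$|\omega_{ij}(n_w)|=\frac{\lambda\gamma_{ij}|\xi_i-\xi_j|}{m_xm_yc_q}.$$
The currents $\gamma_{ij}|\xi_i-\xi_j|$ across the line add up to $\gamma(\calh)$. So the total drop is $h$, and the two unbounded regions have vertical slope zero. As $\psi(P_x)=\psi(P_y)=0$, their forms vanish on the facets $\langle n_x,n_w\rangle$ and $\langle n_y,n_w\rangle$ respectively. Thus $\psi$ vanishes on the three rays of $\hat\sigma$. By concavity $\mu_R\geq\psi\geq0$ on $\hat\sigma$. This proves $\Delta\subset\hat\sigma^\vee$ and (c).
\end{proof}

\subsection{The cover defined by the polyhedron.}\label{ss:polycover}
For $1\le i\le h$ let $\fa_i\subset\calO_{Z,q}$ be generated by the monomials $\chi^\nu$ with $(\nu,h-i)\in\Delta$. By Lemma \ref{lem:poly}(c) these ideals vanish exactly at $q$, so they can be used in \ref{ss:points}. There is a single point of $Z_F$ over $q$.

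Apart from $w^h$, the lattice points on the compact faces of $\Delta$ give minimal generators of the ideals $\fa_i$. Hence their coefficients in the local equation of $Z_F$ are general. This equation is therefore non-degenerate with Newton polyhedron $\Delta$. Let $Z'$ be the strict transform of $Z_F$ under the toric modification given by the normal fan of $\Delta$. It is transversal to the exceptional torus orbits \cite{Kh,Oka}. We read off its structure over $q$, writing $n_i$ for the primitive vector on the ray of $P_i$.

Each interior vertex $i$ gives one irreducible curve, defined by a general polynomial supported on a two-dimensional face. The coefficient of $m'$ on this curve is $\ell(n_i)$. The ray of $\Theta$ gives only legs or smooth points. An edge $ij$ gives $l_{ij}$ edges of $Z'$, where $l_{ij}$ is the lattice length of the dual edge of $\Delta$. Each of them has $c=1/d_{ij}$, where $d_{ij}$ is the index of the cone $\langle n_i,n_j\rangle$. In particular $Z'$ is toroidal over $q$.

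The form $\det(n_i,n_j,\cdot)$ is $d_{ij}$ times a primitive one, and $P_i=n_i/\ell(n_i)$. So Lemma \ref{lem:poly}(b) says that $l_{ij}=\lambda\gamma_{ij}d_{ij}/\ell(n_i)\ell(n_j)$. By (\ref{eq:gamma}) and (\ref{eq:rho}), the total conductance of the edges of $Z'$ given by $ij$ is
\begin{equation}\label{eq:newcond}
\frac{l_{ij}\,\ell(n_i)\ell(n_j)}{d_{ij}\,h\rho}=\frac{\lambda\gamma_{ij}}{h\rho}=\frac{\gamma_q}{\gamma(\calh)}\,\gamma_{ij}.
\end{equation}
Thus, up to merging parallel edges, the cover replaces $q$ by a rescaled copy of $\calh$.

\begin{example}
Let $\calh^+$ be the complete graph on $x,y,i,j_0$, with all conductances equal to $1$. Then $\gamma(\calh)=1$, $P_{j_0}=[\frac12,1]$ and $P_i=[\frac12,\frac13]$. Take $c_q=m_x=m_y=1$ and $h=6$. The vertices of $\Delta$ are the exponents of
$$w^6,\qquad z_1^2w^3,\qquad z_2^2w^3,\qquad z_1^8,\qquad z_2^8 .$$
The two compact facets have normal vectors $n_i=(3,3,2)$ and $n_{j_0}=(1,1,2)$, so $\ell(n_i)=6$ and $\ell(n_{j_0})=2$. The pairs (lattice length, index) are $(1,1)$ for $xi$ and $yi$, $(3,1)$ for $xj_0$ and $yj_0$, and $(2,4)$ for $ij_0$. For all five edges the left side of (\ref{eq:newcond}) is $1/\rho=\gamma_q$.
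\end{example}

\subsection{Realization.}

\begin{theorem}\label{th:real}
Every planar network is realizable.
\end{theorem}

\begin{proof}
The single vertex is realized by the blow-up of a smooth point. By Lemma \ref{lem:moves} it remains to show that the moves preserve realizability. Let $Z$ be a toroidal model of a hypersurface such that $\caln(Z)$ lies over $\caln$. In each case the old vertices keep their numbers $\theta$.

(1) Let the new edge be attached at $v$ and have conductance $\gamma$. For each $v'$ over $v$ choose a general point of $E_{v'}=\{z_1=0\}$. Perform there the weighted blow-up of $(z_1,z_2)$ with coprime weights $(k_1,k_2)$. The new curve has coefficient $k_1m_{v'}$ in the pullback of $m$, and it meets $E_{v'}$ in one edge with $c=1/k_2$. This edge has conductance $k_1m_{v'}^2/k_2\rho$. We choose $k_1/k_2$ so that this equals $\theta_{v'}\gamma$, and give the new vertex the number $\theta_{v'}$.

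(2) Let the loop be attached at $v$ and have conductance $\gamma$. For each $v'$ over $v$ choose positive integers $j,k$ with $jm_{v'}^2/2k\rho=\theta_{v'}\gamma$, and choose $j$ general points of $E_{v'}=\{z_1=0\}$. Apply \ref{ss:points} with $h=2$, taking $\fa_1=(z_2,z_1^k)$ and $\fa_2=(z_2^2,z_1^k)$ at these points. There the equation of $Z_F$ is
$$w^2+\alpha_1z_2w+\alpha_2z_2^2+z_1^k(\alpha_3+\alpha_4w)=0,$$
where the functions $\alpha_i$ have general values at the origin. After factoring the quadratic form in $(z_2,w)$, it becomes $w_1w_2=z_1^k$ in suitable coordinates. This is a loop with $c=1/k$, of conductance $m_{v'}^2/2k\rho$. We map these loops to the new loop of $\caln$.

(3a) Let the two new edges have conductances $\gamma_1$ and $\gamma_2$. Apply Lemma \ref{lem:cyclic}(a) with an $n$ such that $n\gamma_1/\gamma_\epsilon\in\Z$. Of the $n$ copies of each edge over $\epsilon$, map $n\gamma_1/\gamma_\epsilon$ to the first new edge and the others to the second.

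(3b) The new conductances are $\gamma_\epsilon/\xi$ and $\gamma_\epsilon/(1-\xi)$ for some rational $\xi\in(0,1)$. At each edge $q$ over $\epsilon$, subdivide the cone $\sigma$ of \ref{ss:poly} by the ray through $[\xi,0]$. The number $m_xm_yc_q$ is the reciprocal of $|\det(n_x/m_x,n_y/m_y)|$. Hence the two new edges have conductances $\gamma_q/\xi$ and $\gamma_q/(1-\xi)$. The new vertex gets the number $\theta=\gamma_q/\gamma_\epsilon$.

(3c) Let $S$ be the set of edges over $\epsilon$. Choose one $h$ for which Lemma \ref{lem:poly} holds at all $q\in S$, and apply \ref{ss:points} with the ideals of \ref{ss:polycover}. By (\ref{eq:newcond}) each $q$ is replaced by a copy of $\calh$ rescaled by $\gamma_q/\gamma_\epsilon$. The new vertices over $q$ get the number $\theta=\gamma_q/\gamma_\epsilon$.

In all cases (\ref{eq:over}) holds at the new vertices by construction. At an old vertex in (3b) and (3c), it follows by summing over the edges $q$ at that vertex. In (2) and (3c), Theorem \ref{th:elim} provides a hypersurface with the same toroidal data.
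\end{proof}

\section{Finite covers by hypersurface links}\label{s:proofs}

\subsection{Proof of Theorem \ref{th:main}.}
Let $Z$ be a toroidal model as in Lemma \ref{lem:normal}, with link $M$. Choose a root and a root cycle $m$. By Theorem \ref{th:real} there is a toroidal model $Z_1$ of a hypersurface whose network lies over $\caln(Z)$. By Lemma \ref{lem:cyclic}(a) we may assume that $Z_1$ has no legs. Fix a root cycle $m^1$ of $Z_1$, with $\rho_1=-(m^1)^2$.

It remains to adjust the Euler characteristics. Let $Z'$ be obtained from $Z_1$ by Lemma \ref{lem:cyclic} with $n=2$, for a polarization $A$ and an integer $N$ still to be chosen. Then $\caln(Z')$ lies over $\caln(Z)$ with the same numbers $\theta_{v'}$. Take on $Z'$ the root cycle with coefficients $\lambda m^1_{v'}$. The numbers (\ref{eq:ab}) are $\lambda a^0_{v'}$ and $\lambda b^0_{v'}$, where
$$a^0_{v'}=\frac{m^1_{v'}}{m_{p(v')}},\qquad b^0_{v'}=\frac{2\rho_1\theta_{v'}}{\rho\,a^0_{v'}} .$$
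Neither these numbers nor the lattices $H_1(T_{\epsilon'},\Z)$, with their meridians, depend on $A$ or $N$. By Remark \ref{rem:scale} there is a positive integer $\lambda_0$, independent of $A$ and $N$, such that condition (i) of Proposition \ref{prop:cover} holds for all positive multiples $\lambda$ of $\lambda_0$.

The numbers $b^0_{v'}\kappa_{p(v')}$ are positive and rational. Since the intersection form of $Z_1$ is negative definite, there are a polarization $A$ and a positive integer $s$ with
$$-A\cdot E_{v'}=s\,b^0_{v'}\kappa_{p(v')}\qquad\mbox{for all }v'.$$
Fix $k$ as in Lemma \ref{lem:cyclic}. Choose $N$ large with $\lambda_0\mid N+k$, and put $\lambda=2s(N+k)$. Then Lemma \ref{lem:cyclic}(b) gives
$$\kappa_{v'}(Z')=2(N+k)\,s\,b^0_{v'}\kappa_{p(v')}=\lambda b^0_{v'}\kappa_{p(v')},$$
which is condition (ii). By Proposition \ref{prop:cover}, the link of $Z'$ is a finite cover of $M$. \qed

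\subsection{Proof of Theorem \ref{th:nnd}.}
Consider the tree with a central vertex joined to $13$ vertices, each of which is joined to two further end vertices. Give all vertices genus $0$ and self-intersection $-14$. This graph is negative definite, and its plumbed manifold $M$ is a rational homology sphere. Contracting the end vertices gives a toroidal model whose graph is a star with $13$ rays, and in which all $\kappa_v$ are positive.

Suppose that a finite cover of $M$ is the link of a Newton non-degenerate germ $X=\{f=0\}$. After adding high powers of the variables, we may assume that the Newton polyhedron $\Delta$ of $f$ meets the three coordinate axes, cf. \cite{BN}.

Normalize the above toroidal model in the cover. The link determines the minimal good resolution graph \cite{N81}, so $X$ has a toroidal model $Z'$ with the resulting data. Its graph is bipartite. One class $\mathcal C$ lies over the center of the star, and the other class $\mathcal R$ lies over the remaining vertices. Every vertex of $\mathcal C$ has at least $13$ distinct neighbors. Moreover $K_{Z'}+E'$ is ample, so $Z'$ is the log canonical modification of $X$.

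On the other hand, the normal fan of $\Delta$ gives a toroidal model $Z''$ of $X$ whose curves correspond to the compact facets of $\Delta$. Two of these curves meet exactly when the facets share an edge \cite{Oka}. The pair $(Z'',E'')$ is log canonical, so $Z''$ dominates $Z'$. Thus $\mathcal C$ and $\mathcal R$ are sets of compact facets; call the other compact facets {\em contracted}. A connected set of contracted facets maps to one point of $Z'$, so it is adjacent to at most one member of $\mathcal R$.

Up to a projective transformation, $\Delta$ is a 3--polytope with one extra facet at infinity, adjacent only to the three coordinate facets. The adjacency graph of its facets is planar and 3--connected. So each member of $\mathcal R$ is joined to the three coordinate facets by three paths which are disjoint except for their common start. On each path, the first further facet which is not contracted belongs to $\mathcal C$ or is a coordinate facet.

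Now merge with each member of $\mathcal R$ the components of contracted facets adjacent to it. Keep only the edges from $\mathcal R$ to $\mathcal C$ and to the coordinate facets, and discard repeated edges. We get a simple planar bipartite graph on $|\mathcal R|+|\mathcal C|+3$ vertices. The members of $\mathcal R$ have valency at least $3$, and those of $\mathcal C$ at least $13$. If $e$ is the number of edges, Euler's formula gives
$$3|\mathcal R|\le e\le2(|\mathcal R|+|\mathcal C|+3)-4 .$$
Hence $|\mathcal R|\le2|\mathcal C|+2$, and so $e\le6|\mathcal C|+6\le12|\mathcal C|$. This contradicts $e\geq13|\mathcal C|$. \qed

\end{document}
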